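\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\newtheorem{example}[defn]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thrm}[defn]{Theorem}
\newtheorem{mainthrm}{Theorem}
\newenvironment{restate}[1]{\par\medskip\noindent\textbf{Theorem \ref{#1}.}\ \itshape}{\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\title{Ordinal maximin shares and sorted concatenation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the asymptotically optimal ordinal approximation of the maximin share. For $n$ agents with additive valuations, a $1$-out-of-$d$ maximin share allocation always exists with $d=n+O(\log^2 n)$ for goods and with $d=n-O(\log^2 n)$ for chores. The previous bounds were $4\lceil n/3\rceil$ and $\lfloor 9n/11\rfloor$. Both results follow from a theorem on agents with unequal entitlements, which we prove by comparing sorted concatenations of words, as in Partida's work on shifted and threshold matroids. We then derive several consequences: all but $O(\log^2 n)$ agents can receive their full maximin share of goods, the question of Hosseini, Searns and Segal-Halevi on $\ell$-out-of-$d$ shares has the asymptotic answer $d\sim\ell n$, and the allocations can be found in polynomial time.
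\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a set of $m$ indivisible goods, to be divided among $n\geq 2$ agents. Agent $i$ has an additive valuation $v_i:2^M\to\R_{\geq0}$. Her \emph{$1$-out-of-$d$ maximin share} is the largest value she can secure by cutting $M$ into $d$ bundles and keeping the worst one. The case $d=n$ is called her \emph{maximin share}. The same definitions apply to \emph{chores}, where $v_i$ is a cost and the worst bundle is the most expensive one. These shares were introduced by Budish \cite{Bud} and are among the standard benchmarks of fair division.

Kurokawa, Procaccia and Wang \cite{KPW} showed that the agents cannot always receive their maximin shares simultaneously. This leads to the \emph{ordinal approximation problem}: how close to $n$ can $d$ be taken? Let $D(n)$ be the least $d$ such that $n$ agents can always receive their $1$-out-of-$d$ shares of goods. Let $D'(n)$ be the greatest such $d$ for chores. The bound $D(n)\leq 2n-2$ of Aigner-Horev and Segal-Halevi \cite{AS} was lowered to $\lceil 3n/2\rceil$ in \cite{HS}, to $\lfloor 3n/2\rfloor$ in \cite{HSSa}, and to $4\lceil n/3\rceil$ by Akrami, Garg, Sharma and Taki \cite{AGST}. Schwerdtfeger \cite{Sch} recently proved $D(4)\leq5$. For chores, the bound $D'(n)\geq\lfloor 3n/4\rfloor$ of \cite{HSSb} was raised to $\lfloor 9n/11\rfloor$ by Garg, Huang and Segal-Halevi \cite{GHS}. Each general bound loses a constant factor. We show that no such loss is needed.

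\begin{mainthrm}\label{thrm:limit}
The optimal ordinal approximation ratio is $1$ for both goods and chores. That is,
\[\lim_{n\to\infty}\frac{D(n)}{n}=\lim_{n\to\infty}\frac{D'(n)}{n}=1.\]
\end{mainthrm}

Theorem \ref{thrm:limit} comes from an explicit bound. The bound also covers the \emph{$\ell$-out-of-$d$ maximin share} of \cite{BNT}, in which the agent keeps the $\ell$ worst of her $d$ bundles. Hosseini, Searns and Segal-Halevi \cite[Section 1]{HSSa} ask for which $\ell$ and $d$ these shares can be guaranteed, and for which they can be guaranteed in polynomial time. For goods, they prove existence when $d\geq\lfloor(\ell+\frac12)n\rfloor$. Throughout the paper we write
\[\lambda=\lceil\log_2(2n)\rceil.\]

\begin{mainthrm}\label{thrm:ordinal}
Let $1\leq\ell\leq d$. An allocation giving each of $n$ agents her $\ell$-out-of-$d$ maximin share
\begin{enumerate}[i)]
\item always exists for goods if $d\geq\ell(n+40\lambda^2)$, and need not exist if $d<\ell n$;
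\item always exists for chores if $d\leq\ell(n-40\lambda^2)$, and need not exist if $d>\ell n$.
\end{enumerate}
\end{mainthrm}

For example, the bound on $D(10^6)$ drops from $1{,}333{,}336$ to $1{,}017{,}640$. We have not optimized the constant $40$, and for small $n$ the earlier bounds are better. For goods, ours is better whenever $n\geq35{,}000$. We do not determine the order of $D(n)-n$. In particular, this paper does not address the question, going back to \cite{Bud}, of whether $d=n+1$ suffices.

Our main theorem lets the agents have different entitlements. It is stated for the \emph{AnyPrice share} of Babaioff, Ezra and Feige \cite{BEF}, which we recall in Definition \ref{defn:aps}. At entitlement $\ell/d$, this share is at least as good for the agent as her $\ell$-out-of-$d$ maximin share.

\begin{mainthrm}\label{thrm:main}
Let $n$ agents with additive valuations have entitlements $b_1,\ldots,b_n\in[0,1]$, and let $\beta=\max_i b_i$. Suppose that either
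\begin{enumerate}[i)]
\item the items are goods and $\sum_i b_i\leq 1-40\lambda^2\beta$, or
\item the items are chores and $\sum_i b_i\geq 1+40\lambda^2\beta$.
\end{enumerate}
Then some allocation gives every agent $i$ her AnyPrice share at entitlement $b_i$.
\end{mainthrm}

Maximin shares are NP-hard to compute, but our construction does not need their values. So the algorithmic question of \cite{HSSa} has the same asymptotic answer.

\begin{mainthrm}\label{thrm:poly}
For rational input, the allocations of Theorems \ref{thrm:ordinal} and \ref{thrm:main} can be found in deterministic polynomial time.
\end{mainthrm}

We take our language of words from Partida's classification of threshold matroids \cite{Par}. There, an equation between two sums of sets is relaxed to a component-wise inequality between \emph{sorted concatenations}. Sets are then recovered by dealing out the letters of a sorted word in turn \cite[Lemma 4.10]{Par}. Both steps have analogues here. Disjointness of the bundles is relaxed to an inequality for one sorted concatenation, which is a condition that survives rounding. Dealing then supplies bundles for the few agents whom the rounding leaves out. Table \ref{tab:dictionary} matches the two vocabularies.

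\begin{table}[ht]
\centering
\begin{tabular}{cc}\toprule
In \cite{Par} & In fair division\\ \midrule
Weight function & Additive valuation\\
Basis & Bundle worth the agent's share\\
Shifted family & Acceptable bundles of a responsive agent\\
Sorted concatenation & Combined demand of all agents\\ \bottomrule
\end{tabular}
\medskip
\caption{Corresponding notions in the two settings.}
\label{tab:dictionary}
\end{table}

Other ingredients are also borrowed. The picking argument of Lemma \ref{lem:pick} is the reduction to ordered instances of Bouveret and Lema\^itre \cite{BL}. Our rounding follows the bin packing algorithm of Karmarkar and Karp \cite{KK}, which repeatedly merges constraints and passes to a vertex. Eisenbrand, Kakimura, Rothvo\ss{} and Sanit\`a \cite{EKRS} obtained polylogarithmic additive gaps for set systems closed under ordered replacement. In those works all bins accept the same sets, and a rounding error is repaired by opening more bins. Here each agent accepts different sets and receives exactly one. The main work is to repair the errors under this restriction.

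Section \ref{sec:back} reviews shares and words. Section \ref{sec:words} explains how to pass between words and bundles, and Section \ref{sec:round} develops two rounding lemmas. We prove Theorem \ref{thrm:main} in Section \ref{sec:main}. Section \ref{sec:cons} deduces the other theorems, along with a result for valuations that need not be additive.

\section{Background}\label{sec:back}

An \emph{allocation} is a partition of $M$ into possibly empty bundles $A_1,\ldots,A_n$. It gives agent $i$ a share $\mu$ if $v_i(A_i)\geq\mu$ in the case of goods, or $v_i(A_i)\leq\mu$ in the case of chores. Valuations are additive everywhere except in Theorem \ref{thrm:responsive}.

\subsection{Shares and lotteries}

\begin{defn}\label{defn:aps}
Let $b\in[0,1]$. A \emph{$b$-lottery} is a random bundle $B\subseteq M$ which contains each item with probability at most $b$ (for goods) or at least $b$ (for chores). Its \emph{guarantee} to an agent is her value for the worst bundle in its support. Her \emph{AnyPrice share} at entitlement $b$ is the best guarantee of any $b$-lottery.
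\end{defn}

This is one of the two equivalent definitions in \cite{BEF}. The following comparison is well known.

\begin{lemma}\label{lem:aps}
A bundle which gives an agent her AnyPrice share at entitlement $\ell/d$ also gives her the $\ell$-out-of-$d$ maximin share.
\end{lemma}
\begin{proof}
Take a partition attaining her $\ell$-out-of-$d$ share. The union of a uniformly random set of $\ell$ parts is an $(\ell/d)$-lottery whose guarantee is that share.
\end{proof}

\subsection{Words and profiles}

Each agent $i$ ranks the items in weakly decreasing order of $v_i$, breaking ties arbitrarily. Let $w_i(j)$ be the value of her item of rank $j$, so that $w_i(1)\geq\cdots\geq w_i(m)\geq0$. Set $w_i(m+1)=0$.

A \emph{word} is a weakly increasing string of letters from $[m]$. Agent $i$ records a bundle as the word listing the ranks of its items. In general a word may repeat a letter. As in \cite[Definition 4.1]{Par}, the \emph{sorted concatenation} $W+W'$ lists all letters of $W$ and $W'$, with multiplicity, in weakly increasing order. To average words, we encode them by counting functions.

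\begin{defn}
A \emph{profile} is a weakly increasing function $f:\{0,\ldots,m\}\to\R$ with $f(0)=0$. The profile of a word sends $j$ to the number of its letters which are at most $j$. The \emph{weight} of a profile for agent $i$ is
\begin{equation}\label{eq:weight}
w_i(f)=\sum_{j=1}^m w_i(j)\bigl(f(j)-f(j-1)\bigr)=\sum_{j=1}^m\bigl(w_i(j)-w_i(j+1)\bigr)f(j).
\end{equation}
\end{defn}

We identify words with integer-valued profiles. Sorted concatenation then becomes addition, and the weight of the word of a bundle is the value of that bundle.

\begin{example}
For $m=5$, the words $24$ and $25$ have profiles $(0,1,1,2,2)$ and $(0,1,1,1,2)$ on $[5]$. Their sum $(0,2,2,3,4)$ is the profile of $24+25=2245$.
\end{example}

\begin{lemma}\label{lem:mono}
If $f$ is a profile, then $\lfloor f\rfloor$ and $\lceil f\rceil$ are words, and $w_i(\lfloor f\rfloor)\leq w_i(f)\leq w_i(\lceil f\rceil)$.
\end{lemma}
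\begin{proof}
Rounding preserves monotonicity, and all coefficients in the last sum of \eqref{eq:weight} are non-negative.
\end{proof}

\section{Words vs Bundles}\label{sec:words}

Suppose every agent names a word that she finds acceptable. These words may overlap heavily. To obtain an allocation, it is enough to compare their sorted concatenation with the word $12\cdots m$.

\begin{lemma}\label{lem:pick}
Let $W_1,\ldots,W_n$ be words, and let $F$ be the profile of $W_1+\cdots+W_n$.
\begin{enumerate}[i)]
\item If $F(j)\leq j$ for all $j$, there are disjoint bundles $A_i$ and bijections from the letters of $W_i$ to $A_i$ which send each letter $j$ to an item of rank at most $j$ for agent $i$. In particular, $v_i(A_i)\geq w_i(W_i)$.
\item If $F(j)\geq j$ for all $j$, there is an allocation with $v_i(A_i)\leq w_i(W_i)$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $W_1+\cdots+W_n=u_1\cdots u_r$, and remember which agent owns each letter.

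In case i), $p\leq F(u_p)\leq u_p\leq m$ for every $p\leq r$. For $p=1,\ldots,r$, let the owner of $u_p$ take her remaining item of smallest rank. Only $p-1$ items are gone, so this rank is at most $p\leq u_p$.

In case ii), $r\geq m$ and $u_p\leq p$ for every $p\leq m$. For $p=m,\ldots,1$, let the owner of $u_p$ take her remaining item of largest rank. Since $p$ items remain, this rank is at least $p\geq u_p$. Every item is taken, and each costs its recipient at most the weight of the letter used.
\end{proof}

\begin{example}
Let $m=6$, $W_1=24$, $W_2=25$ and $W_3=36$. The $p$th letter of $W_1+W_2+W_3=223456$ is at least $p$. If the agents pick in the order $1,2,3,1,2,3$, then agents $1$ and $2$ each receive one of their two favorite goods, although both named the letter $2$.
\end{example}

The next lemma provides a word that is acceptable for every valuation.

\begin{lemma}\label{lem:deal}
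If a $b$-lottery of goods has guarantee $\mu$ to agent $i$, then the profile $j\mapsto bj$ has weight at least $\mu$. So does the word $j\mapsto\lceil bj\rceil$.
\end{lemma}
\begin{proof}
We have $\mu\leq\E\,v_i(B)\leq b\sum_j w_i(j)$, and the right side is the weight of $j\mapsto bj$. Now apply Lemma \ref{lem:mono}.
\end{proof}

\begin{example}
For $m=8$ and $b=1/3$, this word is $147$. It is the first hand when $12345678$ is dealt in turn into the three hands $147$, $258$ and $36$.
\end{example}

Dealing is too wasteful to use for all agents, since each of them would name the letter $1$. We can, however, afford to deal out the items of very large rank. This will make our bounds independent of $m$. Fix a positive integer $H<m$. We call a profile $f$ \emph{flat with slope $\theta$} if $f(j)$ is an integer for $j\leq H$ and $f(j)=f(H)+\theta(j-H)$ for $j\geq H$.

\begin{lemma}\label{lem:flat}
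Fix an agent $i$ and a $b$-lottery. Each bundle $B$ has a flat profile $f_B$, with slope $\theta_B\geq0$, such that:
\begin{itemize}
\item $f_B$ agrees with the profile of $B$ on $[H]$, and $w_i(f_B)=v_i(B)$.
\item For goods, $\E\,\theta_B\leq b$ and $\E f_B(j)\leq bj$ for $j\leq H$. For chores, the reverse inequalities hold.
\end{itemize}
\end{lemma}
\begin{proof}
Let $L$ be the set of items of rank greater than $H$. Put $\theta_B=v_i(B\cap L)/v_i(L)$, or $\theta_B=b$ if $v_i(L)=0$. This determines $f_B$, and $w_i(f_B)=v_i(B\setminus L)+\theta_Bv_i(L)=v_i(B)$. The inequalities follow from linearity of expectation.
\end{proof}

\section{Rounding Lotteries}\label{sec:round}

In our applications, the inequalities of Lemma \ref{lem:pick} will hold in expectation. We now replace the lotteries by single outcomes while keeping control of these inequalities.

In this section each agent has a probability distribution on her own finite set of \emph{options}. She is \emph{undecided} if its support has more than one element. The \emph{total} of a real function on the options is the sum of its expectations over the agents.

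\begin{lemma}\label{lem:vertex}
Given $r$ functions on the options, we can change the distributions, without enlarging their supports, so that all $r$ totals are preserved and at most $r$ agents are undecided.
\end{lemma}
\begin{proof}
Suppose there are $N$ agents. The admissible distributions form a non-empty polytope, defined by non-negativity and $N+r$ equations. A vertex has at most $N+r$ non-zero coordinates. Each agent accounts for at least one of them, and each undecided agent for at least two.
\end{proof}

From now on, an option $o$ carries a profile $f_o$ on $\{0,\ldots,H\}$ and a number $\theta_o\geq0$. We write $F(j)$ and $\Theta$ for the initial totals of $f_o(j)$ and $\theta_o$. There are too many indices $j$ to preserve every $F(j)$. We preserve only a few, called \emph{checkpoints}, and control the others by monotonicity. For goods, we pay for the error by discarding agents.

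\begin{lemma}\label{lem:down}
Suppose there are $n$ agents and $f_o(H)\leq H$ for every option. Let $\Lambda\geq4$ be an integer with $nH\leq2^\Lambda$. Then there are a set $Q$ of at most $4\Lambda\lambda$ agents and options $o_i$ for the agents $i\notin Q$ such that
\[\sum_{i\notin Q}f_{o_i}(j)\leq F(j)+\lambda\quad\text{for all }j\in[H],\qquad \sum_{i\notin Q}\theta_{o_i}\leq\Theta.\]
\end{lemma}
\begin{proof}
Give each agent an extra option, \emph{discard}, with zero profile, $\theta=0$ and initial probability zero. We work in rounds for as long as the number $N$ of undecided agents is at least $4\Lambda$. A round changes only the distributions of these $N$ agents.

Put $\varepsilon=4\Lambda/N\leq1$. Let $G(j)\leq2^\Lambda$ be the total of $f_o(j)$ over the $N$ agents. The \emph{level} of $j\in[H]$ is the least integer $k\geq0$ with $G(j)\leq(1+\varepsilon)^k$. Since $1+\varepsilon\geq2^\varepsilon$, no level exceeds $\lceil\Lambda/\varepsilon\rceil=\lceil N/4\rceil$. Take the largest index of each non-empty level as a checkpoint. There are at most $N/4+2$ checkpoints.

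Divide the probabilities of the $N$ agents by $1+\varepsilon$, and move the freed probability to discard. The expected number of discards grows by at most $\varepsilon N=4\Lambda$, and the total of $\theta_o$ does not grow. Next apply Lemma \ref{lem:vertex} to these agents, with the following functions: $f_o(j)$ for each checkpoint $j$, the function $\theta_o$, and the indicator of discard. As $N\geq16$, at most $N/4+4\leq N/2$ agents remain undecided.

Let $G'$ be the new total over the same $N$ agents. If $j$ has level $k$ and $j^*\geq j$ is the checkpoint of that level, then
\[G'(j)\leq G'(j^*)=\frac{G(j^*)}{1+\varepsilon}\leq(1+\varepsilon)^{k-1}\leq\max\{G(j),1\}.\]
So a round raises the total of each $f_o(j)$ by at most $1$.

There are at most $\log_2n\leq\lambda-1$ rounds. Afterwards, at most $4\Lambda(\lambda-1)$ agents have decided on discard, and fewer than $4\Lambda$ are undecided. Let $Q$ consist of both groups. Removing $Q$ can only lower the totals.
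\end{proof}

For chores we need lower bounds on the totals, so discarding agents does not help. We instead use the geometric grouping of \cite{KK}. It requires item sizes $1/k(j)$ common to all agents, which we will construct in Proposition \ref{prop:chores}.

\begin{lemma}\label{lem:up}
Suppose there are at most $n$ agents. Let $k:[H]\to\R_{>0}$ be weakly increasing, and suppose that every option satisfies
\[\sum_{j=1}^H\frac{f_o(j)-f_o(j-1)}{k(j)}\leq3\qquad\text{and}\qquad\theta_o\leq\theta^*.\]
Then we can choose an option $o_i$ for every agent so that
\[\sum_i f_{o_i}(j)\geq F(j)-(12\lambda+9)k(j)\quad\text{for all }j\in[H],\qquad\sum_i\theta_{o_i}\geq\Theta-7\theta^*.\]
\end{lemma}
\begin{proof}
We work in rounds for as long as there are $N\geq8$ undecided agents. Define $G$ as before and put
\[S(j)=\sum_{p=1}^j\frac{G(p)-G(p-1)}{k(p)}\leq3N.\]
The level of $j\in[H]$ is now $\lfloor S(j)/12\rfloor$, and the checkpoint of a non-empty level is its smallest index. Apply Lemma \ref{lem:vertex} to the $N$ agents, with the functions $\theta_o$ and $f_o(j)$ for each checkpoint $j$. At most $N/4+2\leq N/2$ agents remain undecided. If $j^*\leq j$ is the checkpoint of the level of $j$, the new total $G'$ satisfies
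\[G'(j)\geq G'(j^*)=G(j^*)\geq G(j)-k(j)\bigl(S(j)-S(j^*)\bigr)\geq G(j)-12k(j).\]

After at most $\lambda-1$ rounds, at most seven agents are undecided. Give them arbitrary options. Every option has $f_o(j)\leq3k(j)$, so this lowers the totals by at most $21k(j)$ and $7\theta^*$, respectively. Since $12(\lambda-1)+21=12\lambda+9$, the lemma follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We now combine the two previous sections.

\begin{restate}{thrm:main}
Let $n$ agents with additive valuations have entitlements $b_1,\ldots,b_n\in[0,1]$, and let $\beta=\max_i b_i$. Suppose that either
\begin{enumerate}[i)]
\item the items are goods and $\sum_i b_i\leq 1-40\lambda^2\beta$, or
\item the items are chores and $\sum_i b_i\geq 1+40\lambda^2\beta$.
\end{enumerate}
Then some allocation gives every agent $i$ her AnyPrice share at entitlement $b_i$.
\end{restate}

The theorem follows by applying Propositions \ref{prop:goods} and \ref{prop:chores} to lotteries which attain the AnyPrice shares. The propositions have $39$ in place of $40$, which leaves room for the algorithm of Section \ref{sec:cons}. Throughout this section, $H=4n^2$. We may assume that $m>H+13\lambda^2$ by adding items of value zero. We put added goods in no bundle of any lottery, and added chores in every bundle.

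We start with goods. Each agent first gives up her claim to a few of her best goods. This makes room for the rounding error and for the words dealt to the discarded agents.

\begin{prop}\label{prop:goods}
Suppose each agent $i$ has a $b_i$-lottery of goods with guarantee $\mu_i$, and $\sum_ib_i\leq1-39\lambda^2\beta$, where $\beta=\max_ib_i$. Then some allocation has $v_i(A_i)\geq\mu_i$ for all $i$.
\end{prop}
\begin{proof}
Let $T=13\lambda^2$, so that $3T\beta\leq1-\sum_ib_i$. The lottery of agent $i$ avoids her $T$ best goods with probability at least $1-T\beta>0$. Conditioning on this event gives an $a_i$-lottery on her other goods, with guarantee at least $\mu_i$, where
\[a_i=\frac{b_i}{1-T\beta}.\]
Until the last step of the proof, let the letter $j\in[m-T]$ stand for rank $T+j$. Lemmas \ref{lem:deal} and \ref{lem:flat} concern one agent at a time, so they apply in this numbering.

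Put $a=\sum_ia_i$ and $\eta=1-a-T\max_ia_i$. Then
\[\eta=\frac{1-\sum_ib_i-2T\beta}{1-T\beta}\geq\frac{1-\sum_ib_i}{3}\geq T\beta.\]
If $\beta\geq1/(2n)$, this gives $\eta\geq1/(2n)$. Otherwise $\sum_ib_i<1/2$ and $\eta\geq1/6$. In both cases, $\eta H\geq n$.

Let the options of agent $i$ be the bundles in the support of her conditioned lottery, with the flat profiles and slopes of Lemma \ref{lem:flat}. Then $F(j)\leq aj$ for $j\leq H$, and $\Theta\leq a$. Since $nH\leq(2n)^3$, Lemma \ref{lem:down} applies with $\Lambda=3\lambda$. It gives a set $Q$ of at most $12\lambda^2$ agents, and a flat profile $g_i$ of weight at least $\mu_i$ for each $i\notin Q$, such that
\[\sum_{i\notin Q}g_i(j)\leq aj+\lambda\]
for $j\leq H$. The slopes sum to at most $a$, so the same inequality holds for $j>H$.

For $i\in Q$, set $g_i(j)=a_ij$. This profile has weight at least $\mu_i$ by Lemma \ref{lem:deal}. As $|Q|\leq T$, we have
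\[\sum_{i=1}^ng_i(j)\leq(1-\eta)j+\lambda\quad\text{for all }j.\]
Let $W_i=\lceil g_i\rceil$. By Lemma \ref{lem:mono}, $W_i$ is a word of weight at least $\mu_i$. For $j\leq H$, only the agents in $Q$ can have non-integer $g_i(j)$, so rounding up adds at most $|Q|$ to the sum. For $j>H$, it adds at most $n\leq\eta j$. Hence
\[\sum_{i=1}^n\lceil g_i(j)\rceil\leq j+\lambda+|Q|\leq j+T\quad\text{for all }j.\]

Now return to the original ranks. The profile of $W_1+\cdots+W_n$ vanishes on $[T]$ and is at most $T+j$ at rank $T+j$. Lemma \ref{lem:pick} gives the required bundles, and leftover goods can be assigned arbitrarily.
\end{proof}

For chores, the rounding leaves some items unassigned, and an arbitrary agent may find them far too expensive. We therefore reserve in advance the agents who are best able to absorb them. Removing these agents also produces the common sizes needed in Lemma \ref{lem:up}.

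\begin{prop}\label{prop:chores}
Suppose each agent $i$ has a $b_i$-lottery of chores with guarantee $\mu_i$, and $\sum_ib_i\geq1+39\lambda^2\beta$, where $\beta=\max_ib_i$. Then some allocation has $v_i(A_i)\leq\mu_i$ for all $i$.
\end{prop}
\begin{proof}
Agents with $b_i=0$ receive nothing and play no further part. The hypothesis implies that more than $39\lambda^2$ agents remain, that $\lambda\geq3$, and that $\beta\geq1/n$. For a remaining agent, every chore lies in some bundle of her lottery, so $w_i(1)\leq\mu_i$. If $\mu_i=0$, she can take all the chores. Thus we may rescale so that every $\mu_i=1$.

Let $R=12\lambda+9$. For $0\leq t\leq2\lambda$, let $p_{i,t}$ be the least $j\in[H]$ with $w_i(j)\leq2^{-t}$, or $H+1$ if there is none. For $t=0,\ldots,2\lambda$ in turn, reserve the $R$ agents with the smallest $p_{i,t}$ among those not yet reserved. Let $j_t$ be the largest of their values $p_{i,t}$. Give each of them the word made of $2^t$ copies of $j_t$, or the empty word if $j_t=H+1$. These words have weight at most $1$ and are flat with slope zero.

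For every other agent, let the options be the bundles in the support of her lottery, with the flat profiles and slopes of Lemma \ref{lem:flat}. Reserve the seven agents whose largest slope is greatest, and give each her profile of largest slope. Let $\theta^*$ be the smallest of these seven slopes. Every option of an unreserved agent then has slope at most $\theta^*$.

In all we reserve $(2\lambda+1)R+7=24\lambda^2+30\lambda+16\leq38\lambda^2$ agents, so there are enough agents for these choices. The entitlements of the unreserved agents have sum
\[a\geq1+\lambda^2\beta\geq1+1/n.\]

Since $j_0=1$, we can define a weakly increasing function on $[H]$ by
\[k(j)=\max\{2^t:j_t\leq j\}.\]
The profiles of the reserved agents sum to at least $Rk(j)$ at each $j\in[H]$. Let $i$ be an unreserved agent, and suppose $k(j)=2^t$. If $t<2\lambda$, then $j<j_{t+1}\leq p_{i,t+1}$, and so $w_i(j)>2^{-t-1}$. If $t=2\lambda$, then $k(j)\geq H$. In both cases,
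\[\frac1{k(j)}\leq2w_i(j)+\frac1H.\]
Summing over the ranks $j\leq H$ that occur in a bundle of cost at most $1$ gives at most $3$. So Lemma \ref{lem:up} applies to the unreserved agents, with $F(j)\geq aj$ and $\Theta\geq a$.

Every agent now has a flat profile $g_i$ of weight at most $1$. The reserved agents make up both losses in Lemma \ref{lem:up}. Hence $\sum_ig_i(j)\geq aj$ for $j\leq H$, and the slopes sum to at least $a$. It follows that $\sum_ig_i(j)\geq aj\geq j+j/n$ for all $j$.

Let $W_i=\lfloor g_i\rfloor$, a word of weight at most $1$. Rounding down does not change the sum for $j\leq H$. For $j>H$, it lowers the sum by at most $n\leq j/n$. So the profile of the sorted concatenation is at least $j$ at every $j$, and Lemma \ref{lem:pick} completes the proof.
\end{proof}

\begin{remark}
The factor $40\lambda^2$ in Theorem \ref{thrm:main}.ii cannot be replaced by a constant. For every $c$, there is a bin packing instance whose items have a fractional cover of integer total weight $z$ by sets of size at most $1$, but do not fit into $z+c$ bins \cite{OAI}; see \cite{Dor} for a quantitative version. Such a cover gives a $(1/z)$-lottery with guarantee at most $1$. So $z+c$ identical agents with entitlement $1/z$ cannot all receive their AnyPrice shares.
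\end{remark}

\section{Consequences of Theorem \ref{thrm:main}}\label{sec:cons}

Equal entitlements give the ordinal bounds of the introduction.

\begin{restate}{thrm:ordinal}
Let $1\leq\ell\leq d$. An allocation giving each of $n$ agents her $\ell$-out-of-$d$ maximin share
\begin{enumerate}[i)]
\item always exists for goods if $d\geq\ell(n+40\lambda^2)$, and need not exist if $d<\ell n$;
\item always exists for chores if $d\leq\ell(n-40\lambda^2)$, and need not exist if $d>\ell n$.
\end{enumerate}
\end{restate}
\begin{proof}
For existence, apply Theorem \ref{thrm:main} with every $b_i=\ell/d$, and then Lemma \ref{lem:aps}. For non-existence, take $d$ items of value $1$ to every agent. Each share equals $\ell$, so goods require $d\geq\ell n$ and chores require $d\leq\ell n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:limit}]
The case $\ell=1$ gives $n\leq D(n)\leq n+40\lambda^2$ and $n-40\lambda^2\leq D'(n)\leq n$. Now use $\lambda=O(\log n)$.
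\end{proof}

Hosseini and Searns \cite{HS} study the fraction of agents who can receive their full maximin share of goods. They obtain $2/3$, and the bound of \cite{AGST} gives $3/4$ asymptotically. The fraction in fact tends to $1$, even when the agents to be served are named in advance.

\begin{thrm}\label{thrm:most}
Given $n$ agents and any set $I$ of at most $n-40\lambda^2$ of them, some allocation of the goods gives every agent in $I$ her $1$-out-of-$n$ maximin share.
\end{thrm}
\begin{proof}
Use Theorem \ref{thrm:main} and Lemma \ref{lem:aps}, with $b_i=1/n$ for $i\in I$ and $b_i=0$ otherwise.
\end{proof}

Part of this statement needs only that the acceptable bundles are shifted, rather than cut out by a weight function. Call a valuation \emph{responsive} if the goods can be ranked so that neither adding a good nor replacing a good by one of smaller rank ever lowers the value of a bundle. In this generality we do not control which agents are served, and our bound depends on $m$.

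\begin{thrm}\label{thrm:responsive}
If $n$ agents have responsive valuations on $m$ goods, then some allocation gives all but $O(\log n\cdot\log(nm))$ of them their $1$-out-of-$n$ maximin shares.
\end{thrm}
\begin{proof}
Give each agent the uniform distribution on the bundles of a partition attaining her share. Use their profiles, with $H=m$ and every $\theta_o=0$, so that $F(j)=j$. Apply Lemma \ref{lem:down} with $\Lambda=2\lambda+\lceil\log_2m\rceil$. The chosen words $W_i$ have a sorted concatenation whose profile is at most $j+\lambda$. Also discard the owners of its first $\lambda$ letters, or of all its letters if there are fewer. The profile that remains is at most $j$, and at most $4\Lambda\lambda+\lambda$ agents have been discarded.

Lemma \ref{lem:pick}.i now gives each remaining agent a bundle whose word is component-wise at most $W_i$; see \cite[Lemma 2.3]{Par}. This bundle is reached from the bundle recorded by $W_i$ by lowering the letters one at a time, from left to right. No such step lowers the value.
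\end{proof}

It remains to make the construction efficient. Suitable lotteries can be found by the standard multiplicative weights method \cite{PST}. We include the short argument, since it is important here that the error falls on the entitlement and not on the value.

\begin{lemma}\label{lem:compute}
Let an agent have AnyPrice share $\mu$ at entitlement $b$, and let $1/\delta\geq2$ be an integer. In time polynomial in the input length and $1/\delta$, we can find a lottery whose guarantee is at least as good as $\mu$, and which contains each item with probability at most $b+5\delta$ (for goods) or at least $b-3\delta$ (for chores).
\end{lemma}
\begin{proof}
We choose $s=m/\delta^2$ bundles one after another and return the uniform distribution on this list. Let $c_g$ count the bundles chosen so far which contain the item $g$. Note that $m\leq e^{s\delta^2}$.

For goods, let $\Phi=\sum_g(1+\delta)^{c_g}$ and give $g$ the price $(1+\delta)^{c_g}/\Phi$. A lottery attaining $\mu$ has expected price at most $b$. So some bundle of value at least $\mu$ has price at most $b$. Round the prices down to multiples of $\delta/m$, and use the knapsack dynamic program to choose a most valuable bundle of rounded price at most $b$. Its value is at least $\mu$, and its true price is at most $b+\delta$. Choosing it multiplies $\Phi$ by at most $1+\delta(b+\delta)$. At the end,
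\[(1+\delta)^{c_g}\leq me^{s\delta(b+\delta)}\leq e^{s\delta(b+2\delta)}.\]
Since $\ln(1+\delta)\geq\delta/(1+\delta)$, we get $c_g/s\leq(1+\delta)(b+2\delta)\leq b+5\delta$.

For chores, use $1-\delta$ in place of $1+\delta$, round the prices up, and choose a least costly bundle of rounded price at least $b$. Its cost is at most $\mu$, and its true price is at least $b-\delta$. At the end, $(1-\delta)^{c_g}\leq e^{-s\delta(b-2\delta)}$. Since $-\ln(1-\delta)\leq\delta/(1-\delta)$, we get $c_g/s\geq(1-\delta)(b-2\delta)\geq b-3\delta$.
\end{proof}

\begin{restate}{thrm:poly}
For rational input, the allocations of Theorems \ref{thrm:ordinal} and \ref{thrm:main} can be found in deterministic polynomial time.
\end{restate}
\begin{proof}
It suffices to treat Theorem \ref{thrm:main}. We first check that its hypotheses imply those of the two propositions with room to spare. For goods, $1-\sum_ib_i\geq\max\{\beta,1-n\beta\}\geq1/(2n)$, and so
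\[1-\sum_ib_i-39\lambda^2\beta\geq\frac{1-\sum_ib_i}{40}\geq\frac1{80n}.\]
For chores, $\sum_ib_i-1-39\lambda^2\beta\geq\beta\geq1/n$.

Apply Lemma \ref{lem:compute} to each agent with $1/\delta=400n(n+39\lambda^2)$. The resulting lotteries satisfy the hypothesis of Proposition \ref{prop:goods} with entitlements $b_i+5\delta$, or that of Proposition \ref{prop:chores} with entitlements $\max\{b_i-3\delta,0\}$. Their supports have polynomial size.

The proofs of these propositions use only sorting, rational arithmetic and fewer than $\lambda$ applications of Lemma \ref{lem:vertex}. Each application asks for a vertex of an explicit polytope, which linear programming finds in polynomial time. The entries of the constraint matrix are zeros, ones, profile values and slopes, all of which have polynomial length and are fixed before the rounding starts. By Cramer's rule, a common denominator of the probabilities therefore gains only polynomially many bits in each round. So the whole construction runs in polynomial time.
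\end{proof}

\end{document}
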